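\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\softO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\pg}[2]{\gamma(#1\leadsto #2)}
\newcommand{\ylow}{\underline{y}}
\newcommand{\algbox}[1]{\par\medskip\noindent\fbox{\parbox{0.97\textwidth}{#1}}\par\medskip}

\begin{document}

\title{Exact Generalized Maximum Flow\\ in Almost-Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic, strongly polynomial algorithm that solves the generalized maximum flow problem exactly with $m^{2+o(1)}$ arithmetic operations, where $m$ is the number of edges. The capacities and multipliers are arbitrary positive numbers, so edges may gain flow as well as lose it. For the uncapacitated problem with demands at $n$ vertices, the bound is $nm^{1+o(1)}$. Both bounds improve on the fastest previous strongly polynomial algorithm, due to Olver and V\'egh, by a factor of $m^{1-o(1)}$. Up to $m^{o(1)}$, they match Orlin's bounds for the ordinary minimum cost flow problem.

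The algorithm works on the dual linear program and has two kinds of steps. The first uses an approximate solver to move the dual variables. The second is exact, and finds edges that can be contracted at a polylogarithmic number of shortest-path computations per vertex removed. In the uncapacitated case, the two together make $\softO(n)$ calls to Dijkstra's algorithm and solve $\softO(n)$ ordinary minimum cost flow problems on integers of $O(\log^2 m)$ bits.

As a consequence, the feasibility of $Ax=b$, $0\le x\le u$, where $A$ has $m$ columns with at most two nonzeros each, can be decided with $m^{2+o(1)}$ operations.
\end{abstract}

\section{Introduction}

Generalized flows describe networks in which a commodity grows or shrinks as it travels. They are among the simplest linear programs that are not ordinary network problems. Their optimal solutions involve products of many multipliers, so an approximate solution may determine an exact one only when its error is exponentially small in the size of the network. For this reason, fast approximation algorithms have not led to comparably fast exact ones. Daitch and Spielman~\cite{DS08} approximated lossy generalized flows in time $\softO(m^{3/2}\log^2(U/\epsilon))$, and left open how to obtain exact solutions and how to treat gains. Approximation algorithms have since become faster and now allow gains~\cite{LS14,JKLS25}. The best strongly polynomial bound for an exact solution has remained cubic in $m$.

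An instance of the \emph{generalized maximum flow problem} is a directed graph with $n$ vertices and $m\ge n$ edges, a source $s$, a sink $t$, and a capacity $c_e>0$ and a gain $\gamma_e>0$ on each edge. If $f_e\in[0,c_e]$ units enter edge $e$, then $\gamma_e f_e$ units leave it. Flow must be conserved at all vertices other than $s$ and $t$, and the net flow into $t$ is to be maximized. In the \emph{generalized transshipment problem}, stated in Section~\ref{sec:labels}, there are no capacities and each vertex has a demand.

We count additions, subtractions, multiplications, divisions and comparisons. An algorithm is \emph{strongly polynomial} if this count is polynomial in $m$ alone and, on rational input, all the numbers it computes have size polynomial in the size of the input. We show that both problems have deterministic strongly polynomial algorithms with the bounds in the chart below. There, $\softO$ hides powers of $\log m$, and the bounds involving $U$ assume that the data are ratios of integers at most $U$.

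\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Weakly polynomial, exact & Strongly polynomial & This paper\\
\hline
\textbf{Generalized Maximum Flow} & & \\
$O(m^{1.5}n^2\log (nU))$ \cite{Vai89} & $O(m^5)$ \cite{Veg17} & $m^{2+o(1)}$\\
$\softO(m^3\log U)$ \cite{GJO97} & $\softO(m^3)$ \cite{OV20} & \\
$\softO(m^2 n\log U)$ \cite{Rad04} & & \\
\hline
\textbf{Generalized Transshipment} & & \\
 & $O(n^3m^2)$ \cite{Veg17} & $nm^{1+o(1)}$\\
 & $\softO(nm^2)$ \cite{OV20} & \\
\hline
\end{tabular}
\end{center}

For comparison, Orlin's algorithm~\cite{Orl93} for ordinary minimum cost flow takes $\softO(m^2)$ operations with capacities and $\softO(nm)$ without them. Strongly polynomial algorithms are also known for minimum cost generalized flow~\cite{DKNOV24}, and a recent preprint gives one for all linear programs~\cite{LP26}. Their exponents are much larger than those in the chart.

\subsection{Moving the labels}

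The dual variables of a generalized flow problem are prices on the vertices, which we call \emph{labels}. Once the labels are fixed, the problem looks like an ordinary minimum cost flow problem with costs $-\ln\gamma_e$~\cite{Tru77}, in which each demand is multiplied by the label of its vertex. The difficulty is that changing the labels changes these demands.

V\'egh~\cite{Veg17} measured progress by the size of the relabeled demands relative to the current error, and arranged that they never decrease. Olver and V\'egh~\cite{OV20} dropped primal feasibility in favor of a condition on the labels, which let them work with integral flows. We use both ideas. However, their algorithm follows the changing demands by unit augmentations, and it makes $\softO(mn)$ of them, each requiring a shortest-path computation.

We move the labels with an approximate solver, and we maintain no flow at all. A small bias in the objective keeps the labels from falling noticeably below the optimal ones. After each call, either some demand grows by a large factor, or the answer proves that the labels of all the large demands must fall a long way together. In the second case, one shortest-path computation tells us how far. We show that $O(n)$ calls suffice. Approximate solvers were used inside an exact algorithm by Dadush, Natura and V\'egh~\cite{DNV20}. Their bounds depend on a condition number of the constraint matrix, which for generalized flows is not bounded by any function of $m$.

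\subsection{Finding edges to contract}

As in the algorithms of Tardos~\cite{Tar85}, Orlin~\cite{Orl93} and V\'egh~\cite{Veg17}, we finish by contracting edges that must be tight at the optimum. An approximate solver cannot identify them, since two paths may have gains that agree to any number of digits.

We wait until some demand is much larger than the error. We then solve an ordinary flow problem exactly, allowing the labels to move so little that the demands are effectively fixed. Only the vertices with large demands take part. We choose the cutoff for ``large'' so that at least half of these vertices get contracted, and this pays for the computation.

\subsection{Outline of the paper}

Section~\ref{sec:labels} introduces labels and states the guarantee of the approximate solver. Section~\ref{sec:flow} reduces the flow problems to finding optimal labels and proves the main theorems. Section~\ref{sec:opt} gives the algorithm for finding optimal labels. The approximate solver is constructed in Appendix~\ref{app:approx}, and the sizes of the numbers are bounded in Appendix~\ref{app:size}.

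\section{Labels and an Approximate Solver}\label{sec:labels}

A \emph{network} is a directed graph with gains $\gamma_e>0$, a sink $t$, and demands $b_i$ of either sign, where $b_t=0$. Parallel edges are allowed. The net flow of $f\ge 0$ into $i$ is
\[
\nabla f_i=\sum_{e\text{ into }i}\gamma_e f_e-\sum_{e\text{ out of }i}f_e .
\]
The \emph{generalized transshipment problem} is to maximize $\nabla f_t$ subject to $f\ge0$ and $\nabla f_i\ge b_i$ for all $i\ne t$. Its dual is to maximize $b^Ty$ over $\Omega$, where
\[
K=\{y\ge 0:\ \gamma_e y_j\le y_i\text{ for every edge }e=(i,j)\},
\qquad
\Omega=\{y\in K: y_t=1\}.
\]
Indeed, for feasible $f$ and $y\in\Omega$,
\begin{equation}\label{eq:duality}
\nabla f_t+b^Ty\ \le\ \sum_i y_i\nabla f_i\ =\ \sum_{e=(i,j)}f_e(\gamma_ey_j-y_i)\ \le\ 0 ,
\end{equation}
and the optimal pairs are those that attain equality. The edge $e=(i,j)$ is \emph{tight} if $\gamma_ey_j=y_i$.

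The gain of a path or cycle is the product of the gains of its edges. A cycle is \emph{generating} if its gain exceeds $1$. A network is \emph{lossy} if every edge has gain at most $1$. In a network without generating cycles, $\pg{i}{j}$ denotes the largest gain of a path from $i$ to $j$. It is $1$ if $i=j$ and $0$ if there is no path. We write $\vee$ and $\wedge$ for the entrywise maximum and minimum, and we compare a vector with a scalar entry by entry.

The following properties are immediate from the definitions. The lattice structure is classical~\cite{CV72}.

\begin{fact}\label{fact:lattice}
Suppose that there is no generating cycle.
\begin{enumerate}
\item $K$ is a convex cone, closed under $\vee$ and $\wedge$. If the network is lossy, then $\one\in K$.
\item For $u>0$, the greatest $y\in K$ with $y\le u$ is given by $\Top(u)_j=\min_i u_i/\pg{i}{j}$.
\item The least element of $\Omega$ is given by $\ylow_i=\pg{i}{t}$.
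\end{enumerate}
In a lossy network, $\Top(u)$ and $\ylow$ can each be computed by one run of Dijkstra's algorithm, multiplying gains in place of adding lengths.
\end{fact}

We use three results about ordinary networks.

\begin{theorem}\label{thm:tools}
There are deterministic algorithms for the following tasks on a graph with $n$ vertices and $m$ edges.
\begin{enumerate}
\item \textup{\cite{BCK23}, following \cite{CKL22}.} Find an exact minimum cost flow in time $m^{1+o(1)}\log U\log C$, when the demands and capacities are integers bounded by $U$ and the costs are integers bounded by $C$.
\item \textup{\cite{HJS25,Li25}.} Find single-source distances in time $\softO(m)\log(nC)$, when the lengths are integers in $[-C,C]$ and there is no negative cycle.
\item \textup{\cite{ST83}.} Find a maximum flow with $O(nm\log n)$ additions, subtractions and comparisons.
\end{enumerate}
\end{theorem}

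Applying the second algorithm to the residual graph of an optimal flow gives optimal potentials. So, ``solving an integer minimum cost flow problem'' will include finding the potentials. From these we build our approximate solver.

\begin{theorem}\label{thm:approx}
$z=\mathtt{ApproxLabels}(w,\xi)$ takes a lossy network, a vector $w$, and $\xi\in(0,1/2)$. It returns $z\in\Omega$ with $z\le 2$ and
\[
w^Tz\ \ge\ \max\{w^Ty:\ y\in\Omega,\ y\le 2\}-\xi\|w\|_1 .
\]
It solves $O(\log^2(n/\xi))$ integer minimum cost flow problems with $O(m)$ edges and data bounded by $(n/\xi)^{O(1)}$. It uses $O(m\log^3(m/\xi))$ further operations.
\end{theorem}

The proof is in Appendix~\ref{app:approx}. There and below, we round a number only to one of a known range of $2^{O(\log^2 m)}$ values, or $(n/\xi)^{O(1)}$ values in the solver. This is done by binary search, so no floor function is needed.

\section{Solving Generalized Flow}\label{sec:flow}

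The results of this section rest on the following theorem, which is proved in Section~\ref{sec:opt}.

\begin{theorem}\label{thm:labels}
$\mathtt{OptimalLabels}$ takes a network without generating cycles that has edges $(t,i)$ and $(i,t)$ for every $i\ne t$. It returns an optimal $y\in\Omega$ whose tight edges, taken without direction, connect all the vertices. It solves $O(n\log^4m)$ integer minimum cost flow problems with $O(m)$ edges and data bounded by $m^{O(\log m)}$. It uses $\softO(nm)$ further operations and is strongly polynomial.
\end{theorem}

\subsection{Generalized Transshipment}

\begin{theorem}\label{thm:trans}
Given a network without generating cycles, we can find an optimal solution of the generalized transshipment problem, or determine that it is infeasible, deterministically and in strongly polynomial time $nm^{1+o(1)}$.
\end{theorem}

\begin{proof}
Let $\Gamma=\prod_e\max(\gamma_e,1/\gamma_e)$ and $\epsilon=1/(2\Gamma^3)$. For each $i\neq t$, add auxiliary edges $(t,i)$ and $(i,t)$ of gain $\epsilon$. This creates no generating cycle, and it forces $\epsilon\le y\le1/\epsilon$ on $\Omega$. Let $y$ be the output of $\mathtt{OptimalLabels}$ on the enlarged network.

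Since $y>0$, an optimal flow $f$ is one that uses only tight edges and has $\nabla f_i=b_i$ for all $i\ne t$. In the variables $F_{e}=f_{e}y_i$, where $e=(i,j)$, this is an ordinary flow on the tight edges with demands $b_iy_i$. We find it with one maximum flow computation.

It remains to remove the auxiliary edges. Consider the connected components formed by the tight original edges. The component of $t$ has labels in $[1/\Gamma,\Gamma]$, and we call its vertices \emph{middle}. Every other component contains an end of a tight auxiliary edge. So its labels are either all at most $\epsilon\Gamma$ (\emph{low}) or all at least $1/(\epsilon\Gamma)$ (\emph{high}). Labels in different classes differ by a factor of at least $2\Gamma$, while an original edge $(i,j)$ has $y_i\ge y_j/\Gamma$. Hence no original edge goes from a lower class to a higher one. An auxiliary edge $(t,i)$ can carry flow only if $i$ is high, and $(i,t)$ only if $i$ is low.

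Suppose some auxiliary edge $(t,i)$ carries flow, and let $H$ be the set of high vertices. Then $\sum_{i\in H}b_iy_i$ is the total of $F$ on these edges, which is positive. As no original edge enters $H$, every $f'\ge0$ on the original edges has $\sum_{i\in H}y_i\nabla f'_i\le0$. So the original problem is infeasible.

Otherwise, discard the flow on the auxiliary edges and set the low labels to zero. The resulting flow and labels are feasible in the original network. The flow uses only tight edges, and $\nabla f_i>b_i$ only where the label is zero. So \eqref{eq:duality} holds with equality. The running time follows from Theorems~\ref{thm:tools} and~\ref{thm:labels}.
\end{proof}

\subsection{Generalized Max-Flow}

\begin{theorem}\label{thm:main}
The generalized maximum flow problem can be solved exactly, deterministically and in strongly polynomial time $m^{2+o(1)}$.
\end{theorem}

\begin{proof}
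We use the standard removal of capacities. Replace each edge $e=(i,j)$ by a new vertex $v_e$ of demand $-c_e$, an edge $(v_e,j)$ of gain $\gamma_e$, and an edge $(v_e,i)$ of gain $1$. The first edge carries $f_e$ and the second carries the unused capacity. Give each $i\notin\{s,t\}$ a demand equal to the total capacity of the edges leaving $i$, and let $b_s=0$. The new network is acyclic and feasible, and it has $O(m)$ vertices and edges. Its optimal solution gives an $f$ that maximizes $\nabla f_t$ subject to $0\le f\le c$ and $\nabla f_i\ge0$ for $i\notin\{s,t\}$.

We restore exact conservation by flow decomposition, as in~\cite{GPT91}. While some $i\notin\{s,t\}$ has $\nabla f_i>0$, walk backward from $i$ along edges of positive flow until reaching $s$, $t$, or a vertex already visited.
\begin{itemize}
\item If the walk reaches $s$ or $t$, or closes a generating cycle, then it supports a flow into $i$ that is conserved at every vertex outside $\{i,s,t\}$. Subtract the largest multiple of this flow that keeps $f\ge0$ and $\nabla f_i\ge0$.
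\item If the walk closes a cycle of gain at most $1$, subtract flow around the cycle until an edge is empty. This changes the net flow at only one vertex, and does not lower it.
\end{itemize}
Neither operation lowers $\nabla f_t$. Each one empties an edge or removes a surplus, and a new surplus arises only when an edge is emptied. So there are $O(m)$ of them, each taking $O(n)$ operations.
\end{proof}

\subsection{Two Nonzeros per Column}

V\'egh~\cite{Veg17} observed that generalized flow algorithms decide the feasibility of linear programs with two nonzeros per column. We include a reduction for bounded variables, in order to record the running time.

\begin{corollary}
Let $A$ have $m$ columns, each with at most two nonzero entries, and no zero row. In strongly polynomial time $m^{2+o(1)}$, we can find an $x$ with $Ax=b$ and $0\le x\le u$, or determine that there is none.
\end{corollary}

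\begin{proof}
We first apply Hochbaum's doubling~\cite{Hoc04}. Replace row $i$ by rows $i^+$ and $i^-$, with right-hand sides $b_i$ and $-b_i$. Each entry $a$ in row $i$ becomes an entry $a$ in row $i^+$ and an entry $-a$ in row $i^-$. Divide the new entries of each column between two copies of the column, so that each copy gets one entry from each original row and no two entries of the same sign. A solution $x$ gives the solution $(x,x)$ of the new system, and a solution $(x',x'')$ of the new system gives the solution $(x'+x'')/2$ of the old one. So, after scaling, we may assume that each column is an edge with a gain. A column with one nonzero is an edge from or to $s$.

Add an edge $(s,i)$ of capacity $-b_i$ when $b_i<0$, and an edge $(i,t)$ of capacity $b_i$ when $b_i>0$, all of gain $1$. If the system is feasible, then a maximum flow saturates the edges into $t$. It gives an $x\in[0,u]$ with $Ax\ge b$, and with equality in every row where $b_i\ge0$. Now apply the same construction to
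\[
-Ax^++Ax^-=Ax-b,\qquad 0\le x^+\le u-x,\qquad 0\le x^-\le x .
\]
This system is feasible if the original one is, and its right-hand side is nonnegative. So the construction solves it with equality, and we return $x+x^+-x^-$. If either maximum flow fails to saturate the edges into $t$, there is no solution.
\end{proof}

\section{Computing Optimal Labels}\label{sec:opt}

In this section $n$ and $m$ refer to the input network, even after contractions. We set
\[
\lambda=\frac{1}{100n},\qquad h=\lceil\log_2 n\rceil,\qquad Q=R^{2h+4},\qquad \sigma=Q^{-10},
\]
where $R$ is the least power of two that is at least $(100m)^3$. We will use $Q\ge(100n)^{18}$ to absorb lower-order terms.

The algorithm repeatedly rewrites the network so that its current labels are all $1$ and its current error is about $1$. For $\psi\in\Omega$ and $\theta>0$, to \emph{rescale by $(\psi,\theta)$} is to set
\[
\gamma_e:=\gamma_e\psi_j/\psi_i\quad\text{for each }e=(i,j),
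\qquad\qquad
b_i:=b_i\psi_i/\theta\quad\text{for each }i .
\]
The new network is lossy. Labels $y$ of the old network correspond to labels $(y_i/\psi_i)_i$ of the new one, and the objective is divided by $\theta$.

To \emph{contract} an edge of gain $1$ is to identify its ends and add their demands. We discard loops, and we keep $b_t=0$, which changes the objective by a constant. Contraction restricts $\Omega$ to the labels that are equal at the two ends.

\begin{definition}
A lossy network is \textbf{$\kappa$-normal} if it has an optimal $y^*\in\Omega$ with
\[
y^*\le\kappa\qquad\text{and}\qquad b^T(y^*-\one)\le\kappa .
\]
In such a network, let $\kappa'=(1+\lambda)\kappa$. A pair $(\psi,\theta)$ with $\psi\in\Omega$ and $\theta>0$ is \textbf{valid} if
\[
\psi\ge\theta,\qquad y^*\le\kappa'\psi,\qquad b^T(y^*-\psi)\le\kappa'\theta .
\]
\end{definition}

Rescaling by a valid pair gives a $\kappa'$-normal network, and it does not decrease any $|b_i|$. The algorithm is as follows.

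\algbox{
$y=\mathtt{OptimalLabels}(\text{network})$
\begin{enumerate}
\item Compute $\bar y_j=1/\pg{t}{j}$ by the Bellman--Ford algorithm. Rescale by $(\bar y,\theta)$, where $\theta=\sum_i|b_i|\bar y_i$, or $\theta=1$ if $b=0$.
\item While $b\ne0$: if $\|b\|_\infty\le Q$ call $\mathtt{Refine}$, and otherwise call $\mathtt{Contract}$.
\item Compute $\ylow$ in the current network. Undo the contractions and rescalings, and return the resulting labels.
\end{enumerate}
}

The vector $\bar y$ is the greatest element of $\Omega$, so the network is $1$-normal after line~1. We will see that the loop runs at most $54n$ times, and $(1+\lambda)^{54n}<2$. In analyzing a single call, we therefore assume that the network is $\kappa$-normal with $1\le\kappa\le\kappa'\le2$, and we fix a corresponding $y^*$.

\subsection{Refining the Labels}

\algbox{
$\mathtt{Refine}$
\begin{enumerate}
\item Let $L=\{i:|b_i|\ge\sigma\}$ and $\delta=Q^{-2}$. Let $w_i=b_i+\delta$ for $i\in L$, and $w_i=0$ otherwise.
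\item Let $z=\mathtt{ApproxLabels}(w,\sigma/(2nQ))$ and $\tau=\max_{i\in L}z_i$.
\item If $\tau\ge Q^{-5}$, take a \emph{short step}. Let $\theta$ be the power of two in $(\tau/(2Q),\tau/Q]$, and let $z'=(1-\theta)z+\theta\one$. For $i\in L$, let $u_i$ be $z'_i$ rounded up to a multiple of $\sigma^2$.
\item Otherwise, take a \emph{long step}. For $i\in L$, define $\rho_i$ so that $\rho_i|b_i|$ is $|b_i|$ rounded up to a multiple of $\sigma^2$. Let
\[
g_j=\max_{i\in L}\frac{\pg{i}{j}}{\rho_i},\qquad
J=\{j\notin L:|b_j|>Q^{-3}g_j\},\qquad
\theta=\max\Big(Q^4g_t,\ 2Q^3\max_{j\in J}|b_j|\Big).
\]
For $i\in L$, let $u_i=\theta\rho_i$.
\item Let $u_t=1$, and let $u_i=2$ for all other $i\notin L$. Rescale by $(\psi,\theta)$, where $\psi=\Top(u)$.
\end{enumerate}
}

A maximum over the empty set is $0$. The roundings serve only to keep the numbers short. Note that $t\notin L$, that $1\le\rho_i\le1+\sigma$, and that $g$ is found by one run of Dijkstra's algorithm. Since $\|w\|_1\le2nQ$, we have
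\begin{equation}\label{eq:z}
w^Ty\le w^Tz+\sigma\qquad\text{for all }y\in\Omega\text{ with }y\le2 .
\end{equation}
We will also use repeatedly that the vertices outside $L$ contribute at most $2n\sigma$ in absolute value to $b^Tx$ whenever $\|x\|_\infty\le2$.

\begin{lemma}\label{lem:short}
In a short step, $(\psi,\theta)$ is valid, and the demand of some vertex of $L$ is multiplied by at least $Q/2$.
\end{lemma}

\begin{proof}
We first show that the bias $\delta$ keeps $z$ from falling far below $y^*$ on $L$. Let
\[
a=(y^*\vee z)-z=y^*-(y^*\wedge z)\ \ge\ 0 .
\]
Both $y^*\vee z$ and $y^*\wedge z$ lie in $\Omega$ and are at most $2$. So $w^Ta\le\sigma$ by \eqref{eq:z}, and $b^Ta\ge0$ because $y^*$ is optimal. Hence
\[
\sigma\ \ge\ w^Ta\ \ge\ b^Ta-2n\sigma+\delta\sum_{i\in L}a_i\ \ge\ -2n\sigma+\delta\sum_{i\in L}a_i ,
\]
which gives $y^*_i\le z_i+3nQ^{-8}$ for $i\in L$. The bias costs little in the objective, since
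\begin{equation}\label{eq:gapz}
b^T(y^*-z)\ \le\ w^T(y^*-z)+2n\sigma+\delta\sum_{i\in L}(z_i-y_i^*)\ \le\ 3n\sigma+n\delta\tau .
\end{equation}

We have $Q^{-6}/2\le\theta\le2/Q$. The vector $z'$ lies in $\Omega$ and satisfies $\theta\le z'\le u\le2$. So $z'\le\psi\le u$, and in particular $\psi_t=1$ and $\psi\ge\theta$. For $i\in L$,
\[
y^*_i\ \le\ z_i+6nQ^{-2}\theta\ \le\ \Big(\frac1{1-\theta}+6nQ^{-2}\Big)z'_i\ \le\ (1+\lambda)u_i .
\]
Outside $L$ we have $y^*_i\le u_i$. Thus $y^*/(1+\lambda)$ is an element of $K$ below $u$, and so $y^*\le(1+\lambda)\psi$.

On $L$, the vectors $\psi$ and $z'$ differ by at most $\sigma^2$. So $|b^T(\psi-z')|\le nQ\sigma^2+2n\sigma\le3n\sigma$. By \eqref{eq:gapz} and $\kappa$-normality,
\[
b^T(y^*-\psi)\ \le\ 6n\sigma+n\delta\tau+\kappa\theta\ \le\ (12nQ^{-4}+2nQ^{-1}+\kappa)\theta\ \le\ \kappa'\theta .
\]
Finally, a vertex $i\in L$ with $z_i=\tau$ has $\psi_i/\theta\ge(1-\theta)\tau/\theta\ge Q/2$.
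\end{proof}

In a long step, the solver has put every label of $L$ near zero in spite of the bias. The next lemma turns this into an inequality that holds on the whole cone $K$. It therefore applies at scales far below the precision of the solver.

\begin{lemma}\label{lem:cert}
In a long step, every $y\in K$ satisfies
$\displaystyle\sum_{i\in L}b_iy_i\le-\frac{\delta}{2}\max_{i\in L}y_i$.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\max_{i\in L}y_i=1$. Let $x=(y\wedge\one)\vee z$. Then $x\in\Omega$ and $x\le2$, and $|x_i-y_i|\le\tau$ for $i\in L$. By \eqref{eq:z},
\[
w^Ty\ \le\ w^Tx+\tau\|w\|_1\ \le\ w^Tz+\sigma+\tau\|w\|_1\ \le\ \sigma+2\tau\|w\|_1\ \le\ \sigma+4nQ^{-4}\ \le\ \delta/2 .
\]
So $\sum_{i\in L}b_iy_i=w^Ty-\delta\sum_{i\in L}y_i\le\delta/2-\delta$.
\end{proof}

\begin{lemma}\label{lem:long}
In a long step, $(\psi,\theta)$ is valid. After rescaling, at least one of the following holds:
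\begin{enumerate}
\item[(a)] some $j\notin L$ has $|b_j|\ge\sigma$;
\item[(b)] some $i\in L$ has $\pg{i}{t}\ge Q^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in K$, let $\mu(y)=\max_{i\in L}y_i/\rho_i$. Multiplying the constraints along a path gives $g_jy_j\le\mu(y)$ for all $j$. In particular $g_t\le\mu(z)\le\tau<Q^{-5}$, and so $\theta\le1/Q$. Also $\theta>0$: if $L$ is nonempty then $g_t>0$, and if $L$ is empty then $J$ is not. For $y\in K$ with $y\le2$,
\begin{equation}\label{eq:small}
|b_j|\,y_j\ \le\ Q^{-3}\max(\theta,\mu(y))\qquad\text{for all }j\notin L .
\end{equation}
For $j\in J$, this holds because $2|b_j|\le Q^{-3}\theta$. For the other $j$, it holds because $|b_j|\le Q^{-3}g_j$.

We claim that $\mu(y^*)\le\theta$. Suppose not, and compare $y^*$ with the least element $\ylow$ of $\Omega$. For $i\in L$ we have $\ylow_i\le\rho_ig_t\le2Q^{-4}\theta$, and for every $j$ we have $0\le y^*_j-\ylow_j\le y^*_j$. By Lemma~\ref{lem:cert} and \eqref{eq:small},
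\[
b^T(y^*-\ylow)\ \le\ -\tfrac12Q^{-2}\mu(y^*)+2nQ^{-3}\theta+nQ^{-3}\mu(y^*)\ <\ 0 .
\]
This contradicts the optimality of $y^*$.

Both $y^*$ and $\theta\one$ are now elements of $K$ below $u$. So $\psi\ge y^*$ and $\psi\ge\theta$, and in particular $\psi_t=1$. For $i\in L$ we have $\theta\le\psi_i\le\theta\rho_i$, so $|b_i|(\psi_i-\theta)\le\sigma^2\theta$. Lemma~\ref{lem:cert} and \eqref{eq:small} give
\[
b^Ty^*\le nQ^{-3}\theta,
\qquad
b^T\psi\ge\theta\sum_{i\in L}b_i-n\sigma^2\theta-nQ^{-3}\theta .
\]
To bound the sum, we use $\kappa$-normality and $b^Ty^*\ge b^Tz\ge-nQ\tau-2n\sigma$:
\[
-\sum_{i\in L}b_i\ \le\ -b^T\one+n\sigma\ \le\ \kappa-b^Ty^*+n\sigma\ \le\ \kappa+nQ^{-4}+3n\sigma .
\]
Together these give $b^T(y^*-\psi)\le(\kappa+\lambda)\theta\le\kappa'\theta$. So the pair is valid.

Suppose that $\theta=2Q^3|b_j|$ for some $j\in J$. Then $g_j<\theta/2$, and so $\psi_j\ge\min(1,\theta/g_j)=1$. The new demand of $j$ has absolute value at least $|b_j|/\theta=Q^{-3}/2$, which gives (a). Otherwise $\theta=Q^4g_t$, and some $i\in L$ has $\pg{i}{t}=\rho_ig_t$. Rescaling divides this gain by $\psi_i\le\theta\rho_i$, which gives (b).
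\end{proof}

\subsection{Contracting Edges}

We certify tight edges by a proximity argument of the kind used in~\cite{Veg17,OV20}. The flow in it need not be feasible. The upper bound on $y^*$ takes the place of feasibility.

\begin{lemma}\label{lem:prox}
In a lossy network, let $y^*\le2$ be optimal. Let $F\ge0$ be supported on edges of gain $1$, with $\sum_{i\ne t}|b_i-\nabla F_i|\le E$. If $F_e>2E$, then $y^*$ is equal at the two ends of $e$.
\end{lemma}

\begin{proof}
Every edge $(i,j)$ in the support of $F$ has $y^*_i\ge y^*_j$. Suppose that this is strict for $e$. Let $\ell$ be the label of the tail of $e$, and let $S=\{i:y^*_i\ge\ell\}$. Define a direction $q$ as follows.
\begin{itemize}
\item If $t\in S$, let $q_i=0$ on $S$ and $q_i=1$ elsewhere.
\item If $t\notin S$, so that $\ell>1$, let $q_i=-y^*_i$ on $S$ and $q_i=0$ elsewhere.
\end{itemize}
In both cases $q_t=0$, and $y^*+\epsilon q\in\Omega$ for small $\epsilon>0$. Indeed, since the network is lossy, constraints within $S$ or within its complement are preserved, and edges leaving $S$ are not tight. Constraints of edges entering $S$ only become looser.

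In both cases $q_i$ is a nonincreasing function of $y^*_i$. So $q_j-q_i\ge0$ on the support of $F$, and this difference is at least $1$ on $e$. As $\|q\|_\infty\le2$,
\[
b^Tq=\sum_{e'=(i,j)}F_{e'}(q_j-q_i)+\sum_{i\ne t}(b_i-\nabla F_i)q_i\ \ge\ F_e-2E\ >\ 0 .
\]
This contradicts the optimality of $y^*$.
\end{proof}

\algbox{
$\mathtt{Contract}$
\begin{enumerate}
\item Let $B$ be the largest power of two that is at most $\|b\|_\infty$, and let $k_r=|\{i:|b_i|\ge BR^{-r}\}|$. Choose $r\in\{0,\dots,h\}$ with $k_{r+1}\le2k_r$.
\item Let $\alpha=BR^{-r-1}$, $\eta=\lambda/(4n\alpha)$ and $E=2500n^2\alpha$. Let $d_i$ be $b_i/\alpha$ rounded toward zero to an integer.
\item Add temporary edges $(t,i)$ and $(i,t)$ of gain $1/(1+\eta)$ for every $i\ne t$. Solve exactly the \emph{ordinary} uncapacitated minimum cost flow problem with cost $\ln(1/\gamma_e)$ on each edge $e$ and net inflow $d_i$ at each $i\ne t$. Let $F$ be the optimal flow and $\ln\psi$ the optimal potentials, with $\psi_t=1$.
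\item Remove the temporary edges, and rescale by $(\psi,1/(1+\eta))$.
\item Contract every edge with $\alpha F_e>2E$.
\end{enumerate}
}

A suitable $r$ exists, because $k_0\ge1$ and $k_{h+1}\le n\le2^h$. The optimality conditions in line~3 say that $\gamma_e\psi_j\le\psi_i$ on every edge $e=(i,j)$, with equality where $F_e>0$. Thus $\psi\in\Omega$, and the temporary edges force $1/(1+\eta)\le\psi\le1+\eta$.

\begin{lemma}\label{lem:contract}
In $\mathtt{Contract}$, the pair $(\psi,1/(1+\eta))$ is valid, and the contractions preserve $y^*$ and $\kappa'$-normality. If they remove $k$ vertices, then $k\ge1$, and line~3 takes $O(k\log^2m)$ runs of Dijkstra's algorithm.
\end{lemma}

\begin{proof}
Since $B\ge Q$, we have $\alpha\ge R^{h+3}$ and $\|b\|_\infty\le2R^{h+1}\alpha\le\alpha^2$. Therefore $\eta\|b\|_\infty\le\alpha$ and $\eta\le\lambda/4$.

By the optimality conditions, the cost of $F$ is $C=\sum_id_i\ln\psi_i$. We have $|b_i-\alpha d_i|\le\alpha$, $|\ln\psi_i|\le\eta$, and $|\psi_i-1-\ln\psi_i|\le\eta^2$. Hence
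\begin{equation}\label{eq:cost}
\big|\alpha C-b^T(\psi-\one)\big|\ \le\ n\alpha\eta+n\|b\|_\infty\eta^2\ \le\ 2n\alpha\eta\ =\ \lambda/2 .
\end{equation}
All edge costs are nonnegative, so $C\ge0$. Thus
\[
b^T(y^*-\psi)\ \le\ \kappa+\lambda/2\ \le\ \kappa'/(1+\eta).
\]
Also $\psi\ge1/(1+\eta)$ and $y^*\le\kappa\le\kappa(1+\eta)\psi$. So the pair is valid.

Next we bound the flow on the temporary edges. As $\psi\in\Omega$, we have $b^T(\psi-\one)\le\kappa$, and so $\alpha C\le3$ by \eqref{eq:cost}. Each temporary edge has cost at least $\eta/2$. So the total of $\alpha F$ on these edges is at most $6/\eta=2400n^2\alpha$.

Rescaling changes each demand by at most $3\eta\|b\|_\infty\le3\alpha$, and it gives gain $1$ to the edges that carry $F$. After line~4, the flow $\alpha F$ on the remaining edges therefore misses the demands by a total of at most
\[
2400n^2\alpha+n\alpha+3n\alpha\ \le\ E .
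\]
The rescaled network is $\kappa'$-normal with $\kappa'\le2$. By Lemma~\ref{lem:prox}, the rescaled $y^*$ is equal at the two ends of each edge contracted in line~5. So it remains feasible and optimal, and the network remains $\kappa'$-normal.

Each of the $k_r$ vertices counted in line~1 has $|b_i|\ge R\alpha$. It is therefore incident to an edge with $\alpha F_e\ge(R\alpha-E)/m>2E$. Hence $k\ge k_r/2\ge k_{r+1}/4$, and $k\ge1$.

For line~3 we use the scaling method of Edmonds and Karp~\cite{EK72}. At most $k_{r+1}\le4k$ entries of $d$ are nonzero, and each has $O(\log^2m)$ bits. We reveal the bits of the $|d_i|$ from the most significant down. Given an optimal integral flow for the current prefixes, we double it. Then, for each vertex whose next bit is $1$, we send one unit between that vertex and $t$ along a shortest residual path. This takes one run of Dijkstra's algorithm on the reduced costs, after which we reset the potentials according to the distances from or to $t$. The method only adds, subtracts and compares costs. So it can be run by multiplying, dividing and comparing gains, and no logarithm is evaluated.
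\end{proof}

\subsection{Running Time}

\begin{lemma}\label{lem:count}
The loop of $\mathtt{OptimalLabels}$ runs fewer than $54n$ times.
\end{lemma}

\begin{proof}
Consider the first $54n$ iterations, or all of them if there are fewer. By induction, Lemmas~\ref{lem:short}, \ref{lem:long} and~\ref{lem:contract} apply to each of them. Regard the vertex formed by a contraction as a new vertex. Then at most $2n$ vertices ever exist, and $|b_i|$ does not decrease while $i$ exists. We count the iterations by type.
\begin{itemize}
\item There are at most $n-1$ calls to $\mathtt{Contract}$.
\item Each short step multiplies some $|b_i|\in[\sigma,Q]$ by at least $Q/2$. Since $\sigma(Q/2)^{12}>Q$, this happens at most $12$ times to each vertex. So there are at most $24n$ short steps.
\item Each long step with outcome (a) raises some $|b_j|$ past $\sigma$. So there are at most $2n$ of them.
\item After a long step with outcome (b), some $i$ has $|b_i|\ge\sigma$, and $y_i\ge Q^{-4}$ for every $y\in\Omega$. So the next iteration is not a long step.
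\end{itemize}
The first three types account for at most $27n-1$ iterations. No two iterations of the last type are consecutive, so there are at most $27n$ of them. The total is less than $54n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
When the loop ends, $b=0$. So the original objective is constant on the set of labels for which all contracted edges are tight. By Lemma~\ref{lem:contract}, this set contains an optimal solution, and so the returned labels are optimal. Their tight edges include the contracted edges and a highest-gain path to $t$ from each remaining vertex, so they connect the graph.

A call to $\mathtt{Refine}$ leaves $\|b\|_\infty\le4Q^7$. For a short step this holds because $\theta\ge Q^{-6}/2$. For a long step it follows from $\psi_i\le\theta\rho_i$ on $L$ and from \eqref{eq:small}. A call to $\mathtt{Contract}$ multiplies $\|b\|_1$ by at most $1+\lambda$. So $\|b\|_\infty\le Q^8$ throughout, and every rounding takes $O(\log Q)=O(\log^2m)$ comparisons.

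Line~1 takes $O(nm)$ operations. Each of the $O(n)$ calls to $\mathtt{Refine}$ makes $O(1)$ runs of Dijkstra's algorithm and one call to $\mathtt{ApproxLabels}$, with $\log(n/\xi)=O(\log^2m)$. By Lemma~\ref{lem:contract}, all the calls to $\mathtt{Contract}$ together make $O(n\log^2m)$ runs of Dijkstra's algorithm. The operation count now follows from Theorem~\ref{thm:approx}. The sizes of the numbers are bounded in Lemma~\ref{lem:size}.
\end{proof}

\section{Final Remarks}

The factor $m^{o(1)}$ comes only from the algorithm for integer minimum cost flow. A nearly-linear time algorithm for that problem would turn our bounds into $\softO(m^2)$ and $\softO(nm)$. These are counts of arithmetic operations rather than bit operations, as the entries of an exact solution can have $\Omega(n)$ bits.

Our method does not solve the minimum cost generalized flow problem. With costs, the dual constraints no longer form a cone, and both the long step and the exact computation in $\mathtt{Contract}$ depend on having one. We do not know whether that problem can also be solved with $m^{2+o(1)}$ operations.

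\appendix

\section{Proof for Section~\ref{sec:labels}}\label{app:approx}

We prove Theorem~\ref{thm:approx}. The solver optimizes over a sequence of small multiplicative boxes, in the manner of box-constrained Newton methods~\cite{CMTV17}. Within each box, the constraints are approximated by difference constraints.

Let $W=\|w\|_1$, which we may assume is positive. For $x\in\Omega$ with $0<x\le2$, define
\[
\operatorname{Box}(x)=\{y\in\Omega:\ x/2\le y\le x\}.
\]

\begin{lemma}\label{lem:box}
Let $\zeta\le1/2$ be a power of two. We can find a point of $\operatorname{Box}(x)$ that maximizes $w^Ty$ to within $17n\zeta W$ by solving $O(\log(1/\zeta))$ integer minimum cost flow problems with data bounded by $O(n/\zeta)$.
\end{lemma}

\begin{proof}
Start from $z=x$. Given $z\in\operatorname{Box}(x)$, write a general point as $y_i=z_i(1+p_i)$, and let $\gamma'_e=\gamma_ez_j/z_i\le1$ for $e=(i,j)$. Then $y\in\operatorname{Box}(x)$ exactly when $p$ lies in the polytope $\Pi$ defined by
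\[
p_t=0,\qquad
\frac{x_i}{2z_i}-1\le p_i\le\frac{x_i}{z_i}-1,\qquad
p_j-p_i\le(1-\gamma'_e)(1+p_j)\quad\text{for }e=(i,j).
\]
The bounds on $p_i$ form an interval that contains $0$ and lies in $[-1/2,1]$. So $1/2\le1+p_j\le2$. Let $\Pi'$ be obtained by replacing the last constraints by $p_j-p_i\le(1-\gamma'_e)/2$. Then
\[
\tfrac14\Pi\ \subseteq\ \Pi'\ \subseteq\ \Pi .
\]
The increase in the objective is $a^Tp$, where $a_i=w_iz_i$. So if $z$ is $G$ short of the maximum over the box, then the maximum of $a^Tp$ over $\Pi'$ is at least $G/4$.

Writing the bounds on $p_i$ as bounds on $p_i-p_t$, we see that $\Pi'$ is a system of difference constraints with right-hand sides in $[0,1]$. Maximizing $a^Tp$ over it is the dual of an ordinary uncapacitated minimum cost flow problem, whose costs are these right-hand sides and whose demands are the $a_i$. Round the costs down to multiples of $\zeta$, and round the demands toward zero to multiples of $\zeta W$. Some optimal flow is acyclic, so we may use the total demand as a capacity. Solve this integer problem, and let $p$ be the optimal potentials. Since the costs were rounded down, $p\in\Pi'$.

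An acyclic optimal flow routes at most $\|a\|_1\le2W$ units along paths of at most $n$ edges. So rounding the costs lowers the optimum by at most $2n\zeta W$. Rounding the demands changes the value of any $p\in\Pi'$ by at most $n\zeta W$. Therefore $a^Tp\ge G/4-4n\zeta W$.

Replacing each $z_i$ by $z_i(1+p_i)$ thus reduces $G$ to at most $\frac34G+4n\zeta W$. Initially $G\le2W$, so $O(\log(1/\zeta))$ repetitions give $G\le17n\zeta W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $k=\lceil\log_2(4/\xi)\rceil$. Let $\zeta$ be the largest power of two for which $\xi'=17n\zeta W$ satisfies $(k+2)\xi'\le\xi W/2$.

Let $x^0=\Top(u)$, where $u_t=1$ and $u_i=2$ for $i\ne t$. Since $\one\le x^0\le u$, this is the greatest element of $\{y\in\Omega:y\le2\}$. Obtain $x^{\ell+1}$ by applying Lemma~\ref{lem:box} to $x^\ell$, and return $z=x^k$.

For the analysis, let $V(x)=\max\{w^Ty:y\in\Omega,\ y\le x\}$. Consider one round, from $x$ to $x'$, and let $y$ attain $V(x)$. The point $(x+y)/2$ lies in $\operatorname{Box}(x)$, and $V(x')\le V(x)$. So
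\[
V(x')-w^Tx'\ \le\ \tfrac12\big(V(x)-w^Tx\big)+\xi' .
\]
The point $x'\vee y$ also lies in $\operatorname{Box}(x)$, so $w^T(x'\vee y)\le w^Tx'+\xi'$. As $(x'\wedge y)+(x'\vee y)=x'+y$, it follows that
\[
V(x')\ \ge\ w^T(x'\wedge y)\ \ge\ V(x)-\xi' .
\]
Applying these two inequalities over $k$ rounds gives
\[
V(x^0)-w^Tx^k\ \le\ k\xi'+2^{-k}\cdot2W+2\xi'\ \le\ \xi W .
\]
There are $O(k\log(1/\zeta))$ flow problems, and setting up each one takes $O(m\log(1/\zeta))$ operations.
\end{proof}

\section{The Sizes of the Numbers}\label{app:size}

\begin{lemma}\label{lem:size}
On rational input, every number computed by $\mathtt{OptimalLabels}$ has size polynomial in the size of the input.
\end{lemma}

\begin{proof}
Call a number \emph{small} if its size is at most a fixed polynomial in the input size, independent of the number of iterations so far. The following are small: the parameters $\lambda,R,Q,\sigma,\alpha,\eta$, the results of all roundings, and any product of at most $n$ input gains or their inverses.

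For an input vertex $i$, let $Y_i$ be the product of all the factors $\psi$ applied so far to the vertex that contains $i$. Let $\Delta$ be the product of all the factors $\theta$. Then $Y_t=1$, and these numbers are small after line~1. The current gain of an edge $(i,j)$ is its input gain times $Y_j/Y_i$, and contracted edges have current gain $1$. So $Y_j/Y_i$ is small whenever $i$ and $j$ have been merged. Naming each current vertex by one of its members, we conclude two things.
\begin{itemize}
\item The current demand of $i$ is $\beta_iY_i/\Delta$, where $\beta_i$ is small.
\item The product of the current gains or their inverses along a simple path from $i$ to $j$, with each edge inverted when it is traversed backward, is $\pi Y_j/Y_i$, where $\pi$ is small.
\end{itemize}

We now examine the new values $Y'$ and $\Delta'=\theta\Delta$ after one iteration. In $\mathtt{Refine}$, each $\psi_j$ equals $u_i/\pg{i}{j}$ for some $i$. So $Y'_j=u_iY_i/\pi$ with $\pi$ small. In a short step, $u_i$ and $\theta$ are small.

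In a long step, $u_i\in\{1,2\}$ for $i\notin L$. For $i\in L$, the number $\hat b_i=\rho_i|b_i|$ is small, and
\[
u_iY_i=\theta\rho_iY_i=\Delta'\,\hat b_i/|\beta_i| .
\]
If $\theta=2Q^3|b_j|$, then $\Delta'=2Q^3|\beta_j|Y_j$. If $\theta=Q^4\pg{i}{t}/\rho_i$, then
\[
\Delta'=\frac{Q^4\pi\Delta}{Y_i\rho_i}=\frac{Q^4\pi|\beta_i|}{\hat b_i},
\]
which is small.

In $\mathtt{Contract}$, $\theta$ is small. Each potential $\psi_j$ is a product of current gains or their inverses along a simple path that starts at $t$. Only the first edge of this path can be temporary. So $Y'_j$ is a small multiple of some $Y_i$.

In every case, $\Delta'$ is a small multiple of $\Delta$ or of some $Y_i$, and each $Y'_j$ is a small multiple of $\Delta'$ or of some $Y_i$. So the largest size grows additively, by a fixed polynomial in each of the $O(n)$ iterations. The numbers used within an iteration are formed from the current data by products along paths, sums over vertices, and polynomially many operations with small numbers. They too have polynomial size.
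\end{proof}

The computations in Section~\ref{sec:flow} also keep the sizes polynomial. The ordinary maximum flow only adds and subtracts. In the proof of Theorem~\ref{thm:main}, each of the $O(m)$ decomposition steps subtracts from $f$ a multiple of a vector of small numbers. The multiplier is a current flow or surplus divided by a small number. So each step multiplies the common denominator of $f$ by a number of polynomial size, while $0\le f\le c$ holds throughout.

\end{document}
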